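\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb, enumitem, mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}

\newcommand \br{\mathbb{R}}
\newcommand \bc{\mathbb{C}}
\newcommand \bh{\mathbb{H}}
\newcommand \Z{\mathbb{Z}}
\newcommand \F{\mathbb{F}}
\newcommand \bp{\mathbb{P}}
\newcommand \sK{\mathsf{K}}
\newcommand \cA{\mathcal{A}}
\newcommand \cO{\mathcal{O}}
\newcommand \cV{\mathcal{V}}
\newcommand \la{\lambda}
\newcommand \ve{\varepsilon}
\newcommand \vp{\varphi}
\newcommand \SO{\mathrm{SO}}
\newcommand \ord{\operatorname{ord}}
\newcommand \Spec{\operatorname{Spec}}
\newcommand \Frac{\operatorname{Frac}}
\newcommand \Hom{\operatorname{Hom}}
\newcommand \dv{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

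\begin{document}

\title[Superintegrable surfaces are algebraic]{Superintegrable surfaces are algebraic:\\ Killing tensors and Kleinian singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Riemannian surface is called \emph{superintegrable} if it carries three functionally independent Killing tensor fields, of arbitrary ranks. We prove that a smooth superintegrable metric is real-analytic, as conjectured by Matveev, and that it is even algebraic in suitable isothermal coordinates. We then show that the algebra of all its Killing tensor fields is finitely generated, normal and Gorenstein, and that it is of one of two types, Euclidean or spherical. In the spherical type the algebra is a deformation of a Kleinian singularity: it is generated by the metric and three tensor fields of ranks $(1,k,k)$, $(2,k,k+1)$, $(3,4,6)$, $(4,6,9)$ or $(6,10,15)$, subject to one relation. We recover the metric from this relation by an explicit formula, and show that every entry of the list occurs on a disc.
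\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

The conservation laws of a geodesic flow which are polynomial in the momenta form an algebra. Its linear part is the Lie algebra of infinitesimal isometries. Its remaining generators, the hidden symmetries, are much harder to find, since each degree leads to a new and larger overdetermined system of differential equations. This paper is concerned with describing the whole algebra at once.

A symmetric tensor field of rank $d$ on a connected Riemannian manifold $(M,g)$ can be viewed as a function on $T^*M$ which is a homogeneous polynomial of degree $d$ on every fibre. It is a \emph{Killing tensor field} if this function Poisson commutes with the Hamiltonian $H(\xi)=|\xi|^2$. Allowing complex coefficients, we obtain a graded algebra $\sK=\sK(M)=\bigoplus_{d \ge 0} \sK_d$, with a Poisson bracket of degree $-1$ for which $H$ is central.

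Most of what is known about $\sK(M)$ concerns symmetric spaces. It is generated by Killing vector fields on the spaces of constant curvature~\cite{Tho} and on $\bc P^n$~\cite{East}, while on $\bh P^n$, $n \ge 3$, quadratic generators have to be added~\cite{MN,DN}. Matveev, Nguyen and Nikolayevsky~\cite{MNN} showed that the classical compact groups have no hidden symmetries of rank two, and the recent preprint~\cite{Mom} treats all ranks on compact groups. These results rest on a transitive isometry group. It is natural to ask which algebras, and which metrics, appear when many Killing tensors are present but no isometries are assumed.

The first case is that of a \emph{superintegrable surface}: a connected $C^\infty$ Riemannian surface with three real Killing tensor fields whose differentials are linearly independent at some point of $T^*M$. Three is the largest possible number. Such surfaces have been studied one choice of ranks at a time: by Koenigs~\cite{Koe} for quadratic integrals, by Matveev and Shevchishin~\cite{MS} for a linear and a cubic integral, and by Valent~\cite{Val} for a linear integral and one of higher rank. There is also an extensive literature on systems with a potential~\cite{MPW}; see~\cite{BKM} for current problems. The closest general result is due to Matveev~\cite{Mat}. He proved that the Poisson bracket of two integrals depends algebraically on the integrals and the Hamiltonian, conjectured that every superintegrable surface is real-analytic in isothermal coordinates, and verified a special case. Our first theorem proves the conjecture in a stronger form.

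\begin{theorem} \label{t:alg}
Every point of a superintegrable surface has an isothermal coordinate system in which the coefficients of the metric and of all Killing tensor fields are real-analytic algebraic functions. In particular, the metric is real-analytic in every isothermal coordinate system.
\end{theorem}

\begin{corollary*}
Suppose that a smooth natural Hamiltonian $|\xi|^2+V$ on a connected Riemannian surface has two integrals, polynomial in the momenta, which together with it are functionally independent at some point. Then the metric and the potential $V$ are real-analytic in isothermal coordinates.
\end{corollary*}

To describe the algebra, recall that $\sK(S^2)=\bc[J_1,J_2,J_3]$, where the $J_i$ are the angular momenta and $H=J_1^2+J_2^2+J_3^2$. For a finite subgroup $\Gamma \subset \SO(3)$, put $R_\Gamma=\sK(S^2)^\Gamma/(H)$. This is the algebra of the Kleinian singularity defined by the preimage of $\Gamma$ in $\mathrm{SU}(2)$. It has three generators, of degrees $d_1,d_2,d_3$, and one relation, of degree $e=d_1+d_2+d_3-1$:
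\begin{equation} \label{eq:table}
{\renewcommand{\arraystretch}{1.4}
\begin{array}{|l|c|c|}
\hline
\Gamma & \text{singularity} & (d_1,d_2,d_3) \\ \hline
\text{cyclic of order } k \ge 1 & \mathrm{A}_{2k-1} & (1,k,k) \\
\text{dihedral of order } 2k \ge 4 & \mathrm{D}_{k+2} & (2,k,k+1) \\
\text{tetrahedral} & \mathrm{E}_6 & (3,4,6) \\
\text{octahedral} & \mathrm{E}_7 & (4,6,9) \\
\text{icosahedral} & \mathrm{E}_8 & (6,10,15) \\ \hline
\end{array}}
\end{equation}
If $z$ is an isothermal coordinate, the \emph{leading part} of $F \in \sK_d$ is its term $a(z)p_z^d$. The leading parts form an algebra, which we denote by $R_+$.

\begin{theorem} \label{t:ADE}
On a superintegrable surface, $\sK$ is a finitely generated normal Gorenstein domain, and exactly one of the following holds.
\begin{enumerate}[label=\emph{(\roman*)},ref=\roman*]
\item \label{it:sph}
\emph{Spherical type.} The graded Poisson algebra $\sK/H\sK$ is isomorphic to some $R_\Gamma$. The algebra $\sK$ is generated by $H$ and three real Killing tensor fields $F_1,F_2,F_3$ of the ranks given in~\eqref{eq:table}, with a single relation $f(F_1,F_2,F_3,H)=0$. The real polynomial $f$ can be scaled so that $\{F_2,F_3\}=\partial_1 f$, and cyclically.

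\item \label{it:euc}
\emph{Euclidean type.} There are an integer $m \ge 1$, a rational number $\kappa \in (0,1]$ and an isothermal coordinate $u$ near a generic point, such that the normalisation of $R_+$ is spanned by the monomials $u^jp_u^d$ with $0 \le j \le \kappa d$ and $j \equiv d \pmod m$.
\end{enumerate}
\end{theorem}

The monomials in~\eqref{it:euc} are leading parts of Killing tensor fields of the flat metric $|du|^2$, which explains the name. In~\eqref{it:sph}, the group $\Gamma$ need not act on the surface. Note that in the spherical type, the least rank of a Killing tensor field which is not a polynomial in $H$ can only be $1,2,3,4$ or $6$.

Our last theorem passes from the relation back to the metric. Let $f(x_1,x_2,x_3,h)$ be a real polynomial which is homogeneous of degree $e=d_1+d_2+d_3-1$ for some positive integer weights $(d_1,d_2,d_3,2)$. Let $\nabla f$ be its gradient in $x=(x_1,x_2,x_3)$, and let $S_f=\{x \in \bc^3 \mid f(x,1)=0\}$. Denote by $\cV_f$ the variety of triples $\vp=(\vp_1,\vp_2,\vp_3)$ of real binary forms in $\xi=(\xi_1,\xi_2)$, of degrees $d_1,d_2,d_3$, such that
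\begin{equation*}
f(\vp,\xi_1^2+\xi_2^2)=0.
\end{equation*}
Rotations of $\xi$ act on $\cV_f$, with velocity $\vp_\theta=\xi_1\partial_2\vp-\xi_2\partial_1\vp$. We call $\vp$ \emph{regular} if neither $\vp_\theta$ nor $\nabla f(\vp,\xi_1^2+\xi_2^2)$ vanishes at a point of $\bc^2 \setminus \{0\}$. For a vector $\psi$ tangent to $\cV_f$ at $\vp$, both $\psi$ and $\vp_\theta$ are orthogonal to $\nabla f$, and we define $\beta_\psi$ by
\begin{equation} \label{eq:beta}
\psi \times \vp_\theta=\beta_\psi \, \nabla f .
\end{equation}

\begin{theorem} \label{t:real}
\begin{enumerate}[label=\emph{(\alph*)},ref=\alph*]
\item \label{it:constr}
The regular triples form a three-dimensional manifold \emph{(}possibly empty\emph{)}, on which $\beta_\psi$ is a linear form in $\xi$. On any disc in this manifold transversal to the rotation orbits, $g(\psi,\psi)=|\beta_\psi|^2$ is a superintegrable Riemannian metric, with Killing tensor fields $\vp_1,\vp_2,\vp_3$.

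\item \label{it:conv}
If $M$ is of spherical type with relation $f$, and $S_f$ is smooth, then an open dense subset of $M$ is locally isometric to discs from~\eqref{it:constr}.

\item \label{it:exist}
Let $f_\Gamma$ be the relation of $\sK(S^2)^\Gamma$. If $f \equiv f_\Gamma \pmod h$ is close enough to $f_\Gamma$ and $S_f$ is smooth, then~\eqref{it:constr} gives a metric on a disc whose algebra of Killing tensor fields is exactly $\bc[x,h]/(f)$.
\end{enumerate}
\end{theorem}

Assertion~\eqref{it:exist} applies to $f=f_\Gamma+\ve h^{e/2}$ for all small $\ve \ne 0$, so every line of~\eqref{eq:table} occurs on a disc. For the icosahedral group, the relation can be brought to the form
\begin{multline*}
x_3^2+x_2^3+x_1^5+x_2(c_1hx_1^3+c_2h^4x_1^2+c_3h^7x_1+c_4h^{10})\\
+c_5h^6x_1^3+c_6h^9x_1^2+c_7h^{12}x_1+c_8h^{15}=0,
\end{multline*}
and for an open set of $c \in \br^8$ we obtain metrics whose hidden symmetries are generated in ranks $6$, $10$ and $15$. Particular superintegrable systems with polyhedral symmetry are known from the angular Calogero--Moser models~\cite{FLP}. We do not enumerate the algebras of Euclidean type, and all the results are two-dimensional (see Remark~\ref{rem:wave}).

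The proofs are organised as follows. In Section~\ref{s:prel} we restrict the integrals to a complexified unit circle and study their zeros and poles; the key fact is Lemma~\ref{l:val}, a variant of Ziglin's lemma~\cite{Zig}. In Section~\ref{s:alg} we deduce that any variation of the integrals which fixes their leading parts is a holomorphic $1$-form on $\bp^1$, hence zero. This gives Theorem~\ref{t:alg}. In Section~\ref{s:ADE} we realise the space of geodesics as a projective surface with canonical divisor $-2E$, where $E$ is ample, and read off Theorem~\ref{t:ADE} from the curve $E$. Theorem~\ref{t:real} is proved in Section~\ref{s:real}. Viewing the points of $M$ as rational curves in the space of geodesics is Hitchin's minitwistor idea~\cite{Hit2} (see~\cite{HN} for nodal curves), and the definition of $\cV_f$ is modelled on his description of twistor lines of gravitational instantons~\cite{Hit1}.

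\section{Preliminaries}
\label{s:prel}

\subsection{Killing tensor fields on surfaces}
\label{ss:kill}

We use the classical prolongation of the Killing equation~\cite{Thomas,Wolf}.

\begin{proposition} \label{p:prol}
Killing tensor fields of rank $d$ on a surface are in linear bijection with the parallel sections of a linear connection on a vector bundle of rank $\frac12(d+1)(d+2)$. The section is formed from the tensor field and its derivatives of order at most $d$, and the connection is formed from the metric and finitely many of its derivatives.
\end{proposition}

Thus $\dim \sK_d \le \frac12(d+1)(d+2)$, and a Killing tensor field is determined by its Taylor series at any point. In particular, $\sK$ is a domain. If $g$ is analytic, then local Killing tensor fields are analytic and extend to the universal cover.

Let $z$ be a local isothermal coordinate, $w=\overline z$, and $g=4\la \, dz \, dw$. With $p,q$ the momenta conjugate to $z,w$, we have
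\[
H=pq/\la, \qquad \{F,G\}=F_pG_z-F_zG_p+F_qG_w-F_wG_q .
\]
Let $F=\sum_{j=0}^d a_jp^{d-j}q^j \in \sK_d$. The coefficients of $p^{d+1}$ and $q^{d+1}$ in the equation $\{H,F\}=0$ show that $a_0$ is holomorphic and $a_d$ is antiholomorphic~\cite{Kol}. Put $F_+=a_0p^d$ and $F_-=a_dq^d$. The maps $F \mapsto F_\pm$ are homomorphisms of graded Poisson algebras, and their images $R_\pm$ are interchanged by complex conjugation. If $F_+=F_-=0$ in one chart, then the same is true in every chart by the identity theorem, and $F \in H\sK$. Hence the algebra $R=\sK/H\sK$ embeds in $R_+ \times R_-$.

From now until the end of Section~\ref{s:ADE}, the surface $M$ is superintegrable. The dimension count in the next lemma is the one used in~\cite{Mat}.

\begin{lemma} \label{l:lead}
The algebras $\sK$ and $R_+$ have transcendence degrees $3$ and $2$. For some $k$ there exist $F,G \in \sK_k$ with $\{F,G\}_+ \ne 0$. Near any point there is an isothermal coordinate $z$ in which the coefficients of all elements of $R_+$ are algebraic over $\bc(z)$.
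\end{lemma}
\begin{proof}
There are three algebraically independent homogeneous elements in $\sK$, and a fourth would contradict the quadratic bound on $\dim \sK_d$. If all homogeneous components of $R_+$ had dimension at most $1$, then $\dim \sK_d \le \dim \sK_{d-2}+2$, which is also impossible. So there are $F,G \in \sK_k$ with $F_+=ap^k$, $G_+=bp^k$ and $t=b/a$ nonconstant. Then $\{F,G\}_+=k(ab'-a'b)p^{2k-1} \ne 0$, and $F_+,G_+$ are algebraically independent. As $R_+$ is a proper quotient of the domain $\sK$, its transcendence degree is $2$.

Near the given point choose $z$ so that the meromorphic function $t$, or $1/t$, has the form $\mathrm{const}+z^s$. Then $t \in \bc(z)$. Every element of degree zero of $\Frac R_+$ is algebraic over $\bc(t)$. One such element is $\{F_+,t\}^k/F_+^{k-1}=k^ka\,(t')^k$, so $a$ is algebraic over $\bc(z)$. For any $cp^d \in R_+$, another such element is $c^k/a^d$, so $c$ is algebraic as well.
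\end{proof}

\subsection{The field of integrals}
\label{ss:field}

Fix a chart and a point $o$ in it. Let $\F$ be an algebraic closure of the field of fractions of $\bc[[z-z(o),w-w(o)]]$. The derivations $\partial_z,\partial_w$ extend to $\F$, and their common kernel is $\bc$. Taking Taylor series at $o$ embeds $\sK$ in $\F[p,q]$. The substitution $q=\la/p$, that is, restriction to the level $H=1$, maps $\sK$ onto a subalgebra $\cA \subset \F[p,p^{-1}]$, and it is injective on each $\sK_d$. Let $L \subset \F(p)$ be the field of fractions of $\cA$.

Using $z,w,p,H$ as coordinates on $T^*M$, we see that the Poisson bracket descends to $L$, where it is given by $\{x,y\}=x_py_z-x_zy_p$. The restriction of the symplectic form to $H=1$ is $\Omega=dp \wedge dz+d(\la/p) \wedge dw$. Differentials of integrals annihilate the kernel of $\Omega$, so $dx \wedge dy$ is a multiple of $\Omega$ for $x,y \in L$. Comparing the coefficients of $dp \wedge dz$ we get
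\begin{equation} \label{eq:Omega}
dx \wedge dy=\{x,y\}\,\Omega, \qquad \{x,y\}=x_py_z-x_zy_p .
\end{equation}
By Lemma~\ref{l:lead}, the bracket on $L$ is nonzero and $L$ has transcendence degree $2$ over $\bc$.

A \emph{place} is a point $p_0 \in \F \cup \{\infty\}$, which we identify with the corresponding valuation $v$ of $\F(p)$. Its local parameter is $u=p-p_0$ or $u=1/p$, and its valuation ring is denoted by $\cO_v$. Any derivation of $\F$, extended so as to annihilate $p$, preserves $\cO_v$. The \emph{order} of a differential form at $v$ is the least valuation of its coefficients in the basis $dz,dw,du$. The form $\Omega$ has order $-\ve(v)$, where $\ve(v)=2$ at the two \emph{null places} $0$ and $\infty$, and $\ve(v)=0$ at all the other, \emph{ordinary}, places.

\begin{lemma} \label{l:val}
Suppose that a place $v$ is nontrivial on $L$. Then there exist $x \in L$ with $v(x)=1$ and $y \in L \cap \cO_v$ whose residue is not in $\bc$. For any such $x,y$ we have $v(\{x,y\})=\ve(v)$.
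\end{lemma}
\begin{proof}
Among the pairs $x,y \in L \cap \cO_v$ with $\{x,y\} \ne 0$, take one for which the order of $dx \wedge dy$, a nonnegative integer, is minimal. If both residues were in $\bc$, we could subtract them and assume that $0<v(x) \le v(y)$. The pair $x,y/x$ would then have smaller order, as $dx \wedge d(y/x)=x^{-1}dx \wedge dy$. So there is $y \in L \cap \cO_v$ with residue $y_0 \in \F \setminus \bc$, and then $dy_0 \ne 0$.

Let $x \in L$ have the least positive valuation $s$, say $x=cu^s+\dotsb$. Then $dx \wedge dy=scu^{s-1}du \wedge dy_0+O(u^s)$, and so $v(\{x,y\})=s-1+\ve(v)=s \pm 1$ by~\eqref{eq:Omega}. But $\{x,y\} \in L$, so its valuation is divisible by $s$. Hence $s=1$.
\end{proof}

\begin{remark} \label{rem:unit}
For every ordinary place $v$ there are $x,y \in L \cap \cO_v$ such that $\{x,y\}$ is a unit of $\cO_v$. This follows from Lemma~\ref{l:val} if $v$ is nontrivial on $L$; otherwise any pair with nonzero bracket will do. By~\eqref{eq:Omega}, at least one of $x_p,y_p$ is then a unit.
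\end{remark}

\subsection{Functions with algebraic Taylor series}
\label{ss:nash}

We will pass from formal series to functions by a category argument of the kind used in the Corominas--Sunyer Balaguer theorem.

\begin{lemma} \label{l:nash}
Let $\phi$ be a real $C^\infty$ function on a disc $U \subset \br^2$ whose Taylor series at every point is algebraic over the ring of polynomials. Then $\phi$ is real-analytic and algebraic.
\end{lemma}
\begin{proof}
For $a \in U$, the real polynomials $P$ in three variables such that $P(x,\phi(x))$ is flat at $a$ form a prime ideal of height one. Let $P_a$ be its irreducible generator, taken up to scaling, and let $D(a)=\deg P_a$. Flatness is a closed condition, and the projective space of polynomials of bounded degree is compact. Hence the sets $\{a \mid P_a=P\}$ and $\{a \mid D(a) \le D\}$ are closed.

Suppose that $D(a)=D$ on an open set. Let $\mu(x)$ be the vector of all monomials of degree at most $D$ in $x$ and $\phi(x)$. Its derivatives of all orders at $a$ span the hyperplane $P_a^\perp$. Locally these hyperplanes are spanned by a fixed collection of derivatives of $\mu$, and differentiating this collection does not lead out of them. So $P_a$ is locally constant on that open set.

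Let $C$ be the closed set of points near which $P_a$ is not constant, and assume that $C \ne \varnothing$. By Baire's theorem, there is a disc $B$ meeting $C$ such that $D(a)$ is bounded on $B \cap C$. Each component of $B \setminus C$ has a boundary point in $B \cap C$, with the same polynomial $P_a$. So $D(a)$ is bounded on $B$. The set where it attains its maximum is open in $B$, and $P_a$ is constant on each component $W$ of this set. Then $W$ is also closed in $B$, so $W=B$, a contradiction.

Thus $P(x,\phi(x))=0$ on $U$ for a single $P \ne 0$. A continuous solution of such an equation is semialgebraic, and a semialgebraic $C^\infty$ function is analytic~\cite[Proposition~8.1.8]{BCR}.
\end{proof}

\section{Proof of Theorem~\ref{t:alg}}
\label{s:alg}

Take a coordinate disc as in Lemma~\ref{l:lead} and any point $o$ in it. The coefficients of the elements of $R_+$ and $R_-$ are algebraic over $\bc(z,w)$. We claim that so are the Taylor series at $o$ of $\la$ and of all coefficients of all Killing tensor fields. In characteristic zero, it suffices to show that they are annihilated by every derivation $\delta$ of $\F$ which vanishes on $\bc(z,w)$. Extend $\delta$ to $\F(p)$ by $\delta p=0$.

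The map $(x,y) \mapsto (\delta x) y_p-(\delta y) x_p$ is an alternating biderivation from $L$ to $\F(p)$. As $L$ has transcendence degree $2$, it is proportional to the bracket: there is $\beta \in \F(p)$ such that
\begin{equation} \label{eq:var}
(\delta x) y_p-(\delta y) x_p=\beta \, \{x,y\} \qquad \text{for all } x,y \in L .
\end{equation}
By Remark~\ref{rem:unit}, $\beta$ has no poles at the ordinary places. We examine the null places.

At $p=\infty$, let $x,y$ be the restrictions of the tensor fields $F,G$ from Lemma~\ref{l:lead}. We have $x=ap^k+O(p^{k-2})$ with $\delta a=0$. So $\delta x=O(p^{k-2})$, and likewise for $y$. Since $\{x,y\}$ has a pole of order exactly $2k-1$, we obtain $\beta=O(p^{-2})$.

At $p=0$, let $x^*,y^*$ be the restrictions of $\overline F,\overline G$. We have $x^*=a^*\la^kp^{-k}+O(p^{2-k})$, where $a^* \ne 0$ is algebraic over $\bc(w)$. With $\ell=\delta\la/\la$, this gives $\delta x^*+\ell p x^*_p=O(p^{2-k})$, and likewise for $y^*$. The left-hand side of~\eqref{eq:var} does not change when $\delta$ is replaced by $\delta+\ell p\partial_p$, so it is $O(p^{1-2k})$. Since $\{x^*,y^*\}$ has a pole of order exactly $2k-1$, the function $\beta$ is regular at $0$.

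Thus $\beta$ is a polynomial vanishing at infinity, and so $\beta=0$. By~\eqref{eq:var}, there is $c \in \F(p)$ such that $\delta=c\,\partial_p$ on $L$. By Remark~\ref{rem:unit} again, $c$ has no poles at the ordinary places. Moreover, $c=\delta x^*/x^*_p=O(p)$ at $0$, and $c=\delta x/x_p=O(p^{-1})$ at $\infty$. Hence $c=0$.

So $\delta$ annihilates the coefficients of all elements of $\cA$. One of them is $a^*\la^k$, which gives $\delta\la=0$. The restriction of $\sum_j a_jp^{d-j}q^j$ has coefficients $a_j\la^j$, so $\delta a_j=0$ as well. This proves the claim. As $o$ was an arbitrary point of the disc, Theorem~\ref{t:alg} follows from Lemma~\ref{l:nash}, applied to $\la$ and to the real and imaginary parts of the coefficients. \qed

\begin{proof}[Proof of the Corollary]
The even and the odd parts of an integral are integrals, so we may assume that each of the two given integrals is even or odd in the momenta. Let their independence with the Hamiltonian hold at a covector over $x_0$. By polynomiality, it then holds at some covector over $x_0$ of energy $E$, for all large $E$. Let $W$ be any relatively compact connected open set containing $x_0$, and let $E>\sup_W V$ be large. The energy level $E$ is the unit cotangent bundle of the Jacobi metric $(E-V)g$ on $W$, and the two flows on it have the same orbits. Multiplying the homogeneous components of our integrals by powers of $|\xi|^2/(E-V)$, we obtain Killing tensor fields which make this metric superintegrable. So $(E-V)\la$ is analytic. Using two values of $E$ we see that $\la$ and $V$ are analytic.
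\end{proof}

\begin{remark} \label{rem:wave}
For Lorentzian metrics, analyticity fails already in dimension three. The plane wave Hamiltonian $H=p_up_v+\frac12p_x^2+\frac12K(u)x^2p_v^2$, with an arbitrary smooth function $K$, has five independent polynomial integrals. They are $H$, $p_v$, the two integrals $ap_x-a'xp_v$ with $a''+Ka=0$, and $p_v(2vp_v+xp_x)-2uH$ (compare~\cite{KT}).
\end{remark}

\section{Proof of Theorem~\ref{t:ADE}}
\label{s:ADE}

By Theorem~\ref{t:alg}, the metric is analytic. We keep the notation of Subsection~\ref{ss:field}.

\subsection{The surface of geodesics}
\label{ss:surface}

Let $\cA_d$ be the space of elements of $L$ which are Laurent polynomials in $p$ involving only the powers $p^{-d},\dots,p^d$.

\begin{lemma} \label{l:sat}
Restriction is an isomorphism $\sK_d \oplus \sK_{d-1} \to \cA_d$. In particular, $\cA=L \cap \F[p,p^{-1}]$. The field $L$ is finitely generated over $\bc$.
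\end{lemma}
\begin{proof}
Injectivity follows by considering parity in $p$. Let $x=y_1/y_2 \in \cA_d$, where $y_1,y_2 \in \cA$. The coefficients of $x$ are rational expressions in those of $y_1,y_2$, so they are analytic on a nonempty open set. Over this set, $x$ is a first integral on the level $H=1$. So are its even and odd parts, because $p \mapsto -p$ reverses the flow. Homogenising them by powers of $H$, we get local Killing tensor fields of ranks $d$ and $d-1$. They extend to the universal cover, and the identity $y_2x=y_1$ shows that the extensions are invariant under the deck transformations. So they are defined on $M$.

Let $x,y \in \cA$ be algebraically independent. If $r$ elements of $\cA$ are linearly independent over $\bc(x,y)$, then $\dim \cA_d \ge rcd^2$ for large $d$, where $c>0$ depends only on $x$ and $y$. As $\dim \cA_d \le (d+1)^2$, the degree of $L$ over $\bc(x,y)$ is finite.
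\end{proof}

\begin{proposition} \label{p:Y}
There exist a normal projective surface $Y$ with function field $L$ and an ample Weil divisor $E$ on $Y$ such that $K_Y \sim -2E$, and
\[
H^0(Y,\cO(dE))=\cA_d \ \text{ for } d \ge 0, \qquad H^1(Y,\cO(dE))=0 \ \text{ for } d \in \Z .
\]
\end{proposition}
\begin{proof}
Let $X$ be a smooth projective surface with function field $L$, and let $\omega$ be the rational $2$-form on $X$ defined by $dx \wedge dy=\{x,y\}\omega$. The inclusion $L \subset \F(p)$ defines a morphism $\Phi: \bp^1_\F \to X_\F$. The \emph{centre} of a place $v$ is the smallest subvariety of $X$, defined over $\bc$, which contains $\Phi(v)$.

Let $r(v) \ge 0$ be the order at $v$ of $dx \wedge dy$, where $x,y$ are local coordinates on $X$ at the centre of $v$. This number is zero for all but finitely many $v$. If the centre is a point, then blowing up that point decreases $r(v)$ and increases none of the other numbers $r(v')$. We can therefore assume that no centre is a point.

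Call an irreducible curve $C \subset X$ \emph{visible} if it is the centre of a place $v$. In that case $v|_L=\ord_C$ by Lemma~\ref{l:val}, so $\Phi$ meets $C$ transversally at $v$. The same lemma and the formula $\omega=dx \wedge dy/\{x,y\}$ give $\ord_C\omega=-\ve(v)$. The centres of the two null places are curves $E_+$ and $E_-$, which may coincide. Let $E$ be their union, taken with multiplicity one. Thus $\omega$ has a double pole along $E$ and has order zero along all other visible curves.

The map $\Phi$ is an immersion: at the places whose centre is a curve this follows from transversality, and at the others from Remark~\ref{rem:unit}. So $\Phi$ is birational onto its image $\Lambda$. The invisible curves are disjoint from $\Lambda$, and hence $K_X \cdot \Lambda=-4$. By adjunction, $\Lambda^2 \ge 2$. This has two consequences. First, the Albanese map of $X$, which contracts the rational curve $\Lambda$, is constant; so $H^1(X,\cO_X)=0$. Second, by the Hodge index theorem, the invisible curves are finite in number and their intersection matrix is negative definite. By~\cite{Gra}, we can contract them and obtain a normal compact analytic surface $Y_0$. Its curves are exactly the visible ones. Therefore $\dv\omega=-2E$ on $Y_0$, and $H^0(Y_0,\cO(dE))=\cA_d$.

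We use Mumford's intersection theory on normal surfaces~\cite{Sak}. Let $x,y \in \cA_k$ be the restrictions of $F,G$ from Lemma~\ref{l:lead}. The effective divisor $\dv x+kE$ does not contain $E_+$. It must meet $E_+$, for otherwise $y/x$ would be regular along the complete curve $E_+$, on which it is nonconstant. So $E \cdot E_+>0$. Using $\overline F,\overline G$ we get $E \cdot E_->0$. Hence $E$ is nef and $E^2>0$. The curves $C$ with $E \cdot C=0$ are disjoint from $E$ and form a negative definite configuration. Contracting them gives a normal surface $Y$, with $\dv\omega=-2E$ and with the same spaces $H^0(\cO(dE))$.

Let $\pi: X \to Y$ be the contraction. By duality, $H^2(Y,\cO_Y)=H^0(Y,\cO(-2E))^*=0$. Since also $H^1(X,\cO_X)=0$, the Leray spectral sequence gives $R^1\pi_*\cO_X=0$. So the singularities of $Y$ are rational, and $Y$ is projective and $\mathbb{Q}$-factorial~\cite{Art}. The divisor $E$ is ample by Nakai's criterion.

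Finally, on a normal projective surface, $H^1(\cO(K_Y+D))=0$ for every nef Weil divisor $D$ with $D^2>0$~\cite[Theorem~5.1]{Sak}. Taking $D=(d+2)E$ gives the required vanishing for $d \ge -1$. For $d \le -2$ it follows by Serre duality.
\end{proof}

The section ring $\widetilde\sK=\bigoplus_{d \ge 0}\cA_dT^d$ of the ample divisor $E$ is finitely generated and normal. By~\cite{Wat}, such a ring is Cohen--Macaulay if $H^1(Y,\cO(dE))=0$ for all $d$, and its graded canonical module is $\bigoplus_d H^0(Y,\cO(K_Y+dE))$. So $\widetilde\sK$ is Gorenstein, with canonical module $\widetilde\sK(-2)$.

By Lemma~\ref{l:sat}, $\widetilde\sK=\sK \oplus \sK T$, with $T^2=H$. Thus $\sK$ is the ring of invariants of an involution of $\widetilde\sK$, and so it is finitely generated and normal. Furthermore, $R=\sK/H\sK=\widetilde\sK/T\widetilde\sK$ is a two-dimensional Gorenstein ring with canonical module
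\begin{equation} \label{eq:can}
\omega_R \cong R(-1).
\end{equation}
As $H$ is not a zero divisor, $\sK$ is Gorenstein. This proves the first assertion of Theorem~\ref{t:ADE}.

\subsection{The leading parts}
\label{ss:lead}

Let $\Sigma$ be the compact Riemann surface whose function field is the degree zero part of $\Frac R_+$. By Lemma~\ref{l:lead}, $R_+$ has nonzero elements of the coprime degrees $k$ and $2k-1$, so $\Frac R_+$ contains an element $\eta \ne 0$ of degree $1$. For a nonconstant $t \in \bc(\Sigma)$, the momentum conjugate to $t$ is $p_t=p/t'(z)=\eta/\{\eta,t\}$. Hence $\Frac R_+$ is the function field of $T^*\Sigma$ with its canonical bracket, and its elements of degree $d$ are the meromorphic sections of $T\Sigma^{\otimes d}$.

Let $N$ be the normalisation of $R_+$. By Demazure's description of normal graded rings~\cite{Dem}, there are rational numbers $b_a$, $a \in \Sigma$, almost all zero, such that
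\begin{equation} \label{eq:N}
N_d=\{s \mid \ord_a s \ge b_a d \ \text{ for all } a \in \Sigma\}, \qquad \sum\nolimits_a b_a<\deg T\Sigma .
\end{equation}
In characteristic zero, derivations of a finitely generated domain preserve its normalisation~\cite{Sei}. Applying this twice we see that $N$ is closed under the bracket.

\begin{lemma} \label{l:orb}
For every $a \in \Sigma$, either $b_a \ge 1$, or $b_a=1-1/m$ for an integer $m \ge 1$.
\end{lemma}
\begin{proof}
Let $b=b_a=1-r/m$, with coprime $r,m \ge 1$. For $s \in N_d$ put $\nu(s)=m\ord_a s-(m-r)d \ge 0$. By the Riemann--Roch theorem, for all large $d$ both $\lceil bd \rceil$ and $\lceil bd \rceil+1$ occur as orders of elements of $N_d$. So there are $s \in N_d$ and $s' \in N_{d'}$, with $d,d'>0$, such that $\nu(s)=0$ and $\nu(s')=1$. In a local coordinate $\tau$ at $a$, write $s=\tau^ip_\tau^d+\dotsb$ and $s'=\tau^{i'}p_\tau^{d'}+\dotsb$. Then
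\[
\{s,s'\}=(di'-d'i)\,\tau^{i+i'-1}p_\tau^{d+d'-1}+\dotsb,
\]
and $di'-d'i \ne 0$ because $i/d=b<i'/d'$. Hence $0 \le \nu(\{s,s'\})=1-r$, and $r=1$.
\end{proof}

All the $b_a$ are thus nonnegative. So~\eqref{eq:N} forces $\Sigma=\bp^1$ and $\sum_a b_a<2$.

Suppose that $b_a=b \ge 1$ at some point. There is at most one other point with a nonzero coefficient, and that coefficient is less than $1$. Choose a coordinate $t$ on $\Sigma$ such that $b_\infty=b$, $b_0=1-1/m$ with $m \ge 1$, and all other coefficients vanish. Then $N$ is spanned by the monomials $t^ip_t^d$ with $(1-1/m)d \le i \le (2-b)d$. The substitution $t=u^m$ gives alternative~\eqref{it:euc} of Theorem~\ref{t:ADE}, with $\kappa=1-m(b-1)$.

The numbers $b_a$ depend only on the graded Poisson algebra $N$. They are all less than $1$ for $R_\Gamma$, which is the algebra of $\Gamma$-invariant holomorphic sections of the powers of $T\bp^1$. So the two alternatives exclude each other.

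\subsection{The spherical type}
\label{ss:sph}

Suppose now that all $b_a<1$. Then $\Sigma$ is an orbifold of positive Euler characteristic. If it has three cone points, it is $\bp^1/\Gamma$ for a non-cyclic $\Gamma$, and $N \cong R_\Gamma$. Otherwise we may assume that the cone points are $t=0$ and $t=\infty$, of orders $k \ge l \ge 1$. Then $N$ is generated by
\begin{equation} \label{eq:spindle}
n_1=tp_t, \quad n_2=t^{k-1}p_t^k, \quad n_3=t^{l+1}p_t^l, \qquad \text{with } n_2n_3=n_1^{k+l},
\end{equation}
and for $k=l$ this is $R_\Gamma$ with $\Gamma$ cyclic. In all cases $N$ is a hypersurface whose relation has degree one less than the sum of the degrees of its generators. So $\omega_N \cong N(-1)$.

We show that the natural map $R \to N$ is an isomorphism. As $N$ is a finite $R$-module of dimension two, $\omega_N=\Hom_R(N,\omega_R)$. By~\eqref{eq:can}, there is therefore a nonzero homomorphism of $R$-modules $\rho: N \to R$ of degree zero. The module $N$ is torsion free of rank one over $R_+$. If $\rho$ had a nonzero kernel, its image would be a nonzero submodule of $R$ of dimension less than two, which is impossible in a Cohen--Macaulay ring. So $\rho$ is injective, and $\rho(1)$ is a nonzero constant. Then $\rho$ is surjective, and the map $R \to N$ is a multiple of its inverse.

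Next we exclude the case $k>l$ in~\eqref{eq:spindle}. Let $F_1 \in \sK_1$ represent $n_1$. The derivation $\{n_1,\cdot\}$ of $R$ is diagonalisable, its kernel is $\bc[n_1]$, and its eigenvalues on $n_2,n_3$ are $-1,1$. Choose representatives $F_2,F_3$ of $n_2,n_3$ in the corresponding generalised eigenspaces of $\{F_1,\cdot\}$. Their product lies in the generalised kernel, which is $\bc[F_1,H]$ by a comparison of dimensions in each degree. Consequently
\[
F_2F_3=F_1^r\prod\nolimits_i(F_1^2-\tau_iH)^{r_i}, \qquad \tau_i \in \bc, \quad r+2\sum\nolimits_i r_i=k+l .
\]
Factor both sides into linear forms in $\F[p,q]$. Since $k>l$, the form $F_2$ takes more than half of the linear factors of one of the powers on the right. So $F_2$ is divisible by $F_1$ or by some $F_1^2-\tau_iH$. By Lemma~\ref{l:sat}, the quotient is a Killing tensor field. This gives $n_2 \in n_1N$, which is false. Hence $R \cong R_\Gamma$ for some $\Gamma$.

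It follows that $\sK$ is generated by $H$ and three elements $F_1,F_2,F_3$ of the ranks~\eqref{eq:table}. They can be taken real, since conjugation preserves $\sK$ and fixes $H$. The relation of $R_\Gamma$ lifts to a relation $f$ of degree $e$, which can also be taken real. The surjection $\bc[x,h]/(f) \to \sK$ is an isomorphism, since it is so modulo $H$ and $H$ is not a zero divisor.

Finally, the Poisson bracket and the bracket defined by $\nabla f$ are alternating biderivations of $\sK$ which annihilate $H$. So
\[
(\{F_2,F_3\},\{F_3,F_1\},\{F_1,F_2\})=\gamma\nabla f
\]
for some nonzero $\gamma \in \Frac\sK$ of degree zero. Kleinian singularities are isolated, so the zero set of $\nabla f$ in $\Spec\sK$ is a cone meeting $H=0$ at most at the origin. It therefore has dimension at most one. By normality, $\gamma \in \sK_0=\bc$. It is real, and we absorb it into $f$. This completes the proof of Theorem~\ref{t:ADE}. \qed

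\section{Proof of Theorem~\ref{t:real}}
\label{s:real}

\subsection{From the relation to the metric}
\label{ss:constr}

Let $\vp$ be regular. The linearisation of the equation of $\cV_f$ at $\vp$ is the map $\psi \mapsto \nabla f \cdot \psi$, from a space of dimension $e+4$ to a space of dimension $e+1$. For $\psi$ in its kernel, the function $\beta_\psi$ in~\eqref{eq:beta} is regular on $\bc^2 \setminus \{0\}$ and homogeneous of degree one. So it is a real linear form. If $\beta_\psi=0$, then $\psi=c\,\vp_\theta$, where $c$ is regular of degree zero, hence constant. So the kernel has dimension at most $3$. It follows that the linearisation is surjective, that the regular triples form a three-dimensional manifold, and that $\psi \mapsto \beta_\psi$ is surjective with kernel $\br\vp_\theta$.

Let $U$ be a disc transversal to the rotation orbits. Define a coframe $\sigma^1,\sigma^2$ on $U$ by $\beta_\psi=\xi_2\sigma^1(\psi)-\xi_1\sigma^2(\psi)$, so that $g=(\sigma^1)^2+(\sigma^2)^2$. The unit cotangent bundle of $g$ is $U \times S^1$, with $\xi=(\cos\theta,\sin\theta)$ and the Liouville form $\alpha=\xi_1\sigma^1+\xi_2\sigma^2$. The evaluation map $\Psi(\vp,\xi)=\vp(\xi)$ sends $U \times S^1$ to the smooth part of $S_f$, which carries the area form $\omega=dx_1 \wedge dx_2/\partial_3f$. By~\eqref{eq:beta},
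\[
\Psi^*\omega(\psi,\partial_\theta)=\beta_\psi(\xi)=d\alpha(\psi,\partial_\theta).
\]
So the closed form $\Psi^*\omega-d\alpha$ is the pullback of a form on $U$. Under $\xi \mapsto -\xi$, the form $\alpha$ changes sign, and so does $\Psi^*\omega$, because $d_1+d_2-(e-d_3)=1$. Therefore $\Psi^*\omega=d\alpha$.

Hence $\Psi$ has rank two, and its fibres are tangent to the kernel of $d\alpha$, that is, to the geodesic flow. So $\vp_1,\vp_2,\vp_3$ are Killing tensor fields, two of which are independent together with $H$. Their brackets are the components of $\nabla f$, up to a common sign. This proves~\eqref{it:constr}.

\subsection{From the metric to the relation}
\label{ss:conv}

Let $M$ be of spherical type, with $f$ scaled as in Theorem~\ref{t:ADE}. Writing $F_1,F_2,F_3$ in an orthonormal frame gives a triple $\vp \in \cV_f$. Let $D_1,D_2$ be the covariant derivatives along the vectors of the frame. For a Killing tensor field $F$ we have $\xi_1D_1F+\xi_2D_2F=0$, so $D_1F=-\xi_2F'$ and $D_2F=\xi_1F'$ for a binary form $F'$. This gives $\{F,G\}=F_\theta G'-G_\theta F'$, and hence
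\begin{equation} \label{eq:cross}
\vp_\theta \times \vp'=\nabla f .
\end{equation}
In particular, $\vp$ is regular as soon as $\nabla f$ has no zeros along it. If the frame is moved by parallel transport with velocity $v$, then $\vp$ moves with velocity $\psi=(\xi_1v_2-\xi_2v_1)\vp'$. By~\eqref{eq:cross}, $\beta_\psi=\xi_2v_1-\xi_1v_2$, so $|\beta_\psi|=|v|$. Thus near a regular triple, the map from the frame bundle to $\cV_f$ is a local diffeomorphism, and it identifies the metric of $M$ with the metric from~\eqref{it:constr}.

Suppose that $S_f$ is smooth, in the sense that $\nabla f(x,1) \ne 0$ on it. Then $\nabla f \ne 0$ whenever $\xi_1^2+\xi_2^2 \ne 0$. On the open dense subset of $M$ where the leading parts of $F_1,F_2,F_3$ do not all vanish, $\vp$ maps the two null directions to smooth points of the Kleinian singularity. So $\nabla f \ne 0$ there as well. This proves~\eqref{it:conv}.

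\subsection{Existence}
\label{ss:exist}

The algebra $A_\Gamma=\sK(S^2)^\Gamma$ is the algebra of Killing tensor fields of the smooth part of $S^2/\Gamma$, so Subsection~\ref{ss:conv} applies to it and to its relation $f_\Gamma$. We saw that $\nabla f_\Gamma$ vanishes on a cone of dimension at most one in $\Spec A_\Gamma$. Its preimage in $\Spec\sK(S^2)=\bc^3$ is contained in finitely many lines. The complexified cotangent plane at a point $o \in S^2$ is mapped isomorphically to the plane $o^\perp \subset \bc^3$, which for generic $o$ contains none of these lines. So $\cV_{f_\Gamma}$ contains a regular triple.

By Subsection~\ref{ss:constr} and the implicit function theorem, for $f$ close to $f_\Gamma$ we obtain metrics $g_f$ on a fixed disc $U$. These metrics and their three Killing tensor fields depend smoothly on $f$, and $g_{f_\Gamma}$ is round. Let $f \equiv f_\Gamma \pmod h$ and $A_f=\bc[x,h]/(f)$. As $A_f/hA_f=R_\Gamma$ is a normal domain, $A_f$ is a normal domain of dimension three. Its image in $\sK(U,g_f)$ has the same dimension, so $A_f \subset \sK(U,g_f)$.

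Consider any sequence $f_j \to f_\Gamma$ of such polynomials with $S_{f_j}$ smooth, and put $\sK^j=\sK(U,g_{f_j})$. It suffices to show that $\sK^j=A_{f_j}$ along a subsequence.

\smallskip
\emph{Step 1: the ranks of the generators of $\sK^j$ are bounded.} Let $N$ be the algebra~\eqref{eq:N} for $\sK^j$. By regularity, the brackets of our three tensor fields have leading parts which are not all zero. So the Poisson homomorphism $R_\Gamma \to N$ has a two-dimensional image and is injective. It is given by pulling back along a nonconstant map $\Sigma \to \bp^1/\Gamma$. At a point of ramification index $s$, pulling back multiplies the quantity $\ord-d$ by $s$. At every point of $\bp^1/\Gamma$, this quantity is negative for some element of $R_\Gamma$. So all $b_a<1$, and $\sK^j$ is of spherical type, with some group $\Gamma_j$. Since $R_\Gamma \subset R_{\Gamma_j}$, comparing the growth of dimensions gives $|\Gamma_j| \le |\Gamma|$. Passing to a subsequence, we may assume that $\Gamma_j$ does not depend on $j$. Then neither does $\dim\sK^j_d$, and $\sK^j$ is generated in ranks at most some fixed number $D$.

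\smallskip
\emph{Step 2: $\sK^j$ is a finite $A_{f_j}$-module.} By Proposition~\ref{p:prol} and a diagonal argument, we may assume that for every $d$, suitable bases of $\sK^j_d$ converge to a basis of a space $B_d$ of Killing tensor fields of the round metric. Then $B=\bigoplus_d B_d$ is an $A_\Gamma$-submodule of $\bc[J_1,J_2,J_3]$, so it is finitely generated. Hence there is $d_0$ such that for all $d \ge d_0$,
\[
B_d=HB_{d-2}+F_1B_{d-d_1}+F_2B_{d-d_2}+F_3B_{d-d_3}.
\]
Surjectivity is an open condition, so for large $j$ the same equality holds for $\sK^j$ in the degrees $d_0 \le d<d_0+D$. The algebra $\sK^j/(H,F_1,F_2,F_3)$ is generated in degrees at most $D$ and vanishes in these $D$ consecutive degrees. It is therefore finite-dimensional, which proves the claim.

\smallskip
\emph{Step 3: $\sK^j=A_{f_j}$.} Let $\cA^j$ be the restriction of $\sK^j$ to $H=1$. It is normal by Lemma~\ref{l:sat}, and by Step~2 the map $\Spec\cA^j \to S_{f_j}$ is finite. This map respects the brackets up to sign, and the bracket on $S_{f_j}$ is nondegenerate. So it is unramified at every smooth point of $\Spec\cA^j$, and by purity of the branch locus it is an unramified covering. The surface $S_{f_j}$ is a smooth fibre of a weighted homogeneous deformation of a Kleinian singularity. It is thus diffeomorphic to the Milnor fibre, which is simply connected~\cite{Mil,Slo}. So the covering is an isomorphism.

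Therefore every $F \in \sK^j_d$ has the same restriction as some element of $A_{f_j}$. By parity we may take this element $G$ to be homogeneous, and then $H^rF=H^sG$ for some $r,s \ge 0$. So $F$ lies in the field of fractions of $A_{f_j}$. It is also integral over this normal ring, and hence $F \in A_{f_j}$. This proves~\eqref{it:exist}.

\smallskip
Finally, $e$ is even in every line of~\eqref{eq:table}, and the polynomial $f_\Gamma(x,1)$ has finitely many critical values. So $f=f_\Gamma+\ve h^{e/2}$ satisfies the assumptions of~\eqref{it:exist} for all small $\ve \ne 0$, as stated in the Introduction. \qed

\end{document}
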